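\documentclass[11pt]{amsart}
\usepackage{amssymb,bbm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Mat}{\mathsf{Mat}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\diag}{\mathsf{diag}}
\newcommand{\kk}{\mathbbm{k}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\kN}{\mathcal{N}}
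\newcommand{\kO}{\mathcal{O}}
\newcommand{\kS}{\mathcal{S}}
\newcommand{\lar}{\longrightarrow}

\title[Representation type of surface singularities]{On the Cohen--Macaulay representation type of surface singularities: gluing data and matrix problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Cohen--Macaulay representation type of all complex Cohen--Macaulay surface singularities. Such a singularity is wild unless it has only nodes in codimension one and its normalization, together with the conductor, is log canonical. The exceptions are exactly the finite quotients of smooth germs, simple elliptic singularities, cusps and degenerate cusps. For normal singularities, this proves a conjecture of Drozd, Greuel and Kashuba.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
By results of Herzog \cite{Herzog}, Auslander \cite{Auslander} and Esnault \cite{Esnault}, a normal complex surface singularity has finitely many indecomposable maximal Cohen--Macaulay modules if and only if it is a quotient singularity. The next case was treated by Kahn \cite{Kahn}. He described these modules over a simple elliptic singularity in terms of vector bundles on the exceptional curve, and found that they depend on one continuous parameter. Drozd, Greuel and Kashuba \cite{DGK} extended this description to cusps and deduced that log canonical singularities are of finite or tame type. They proved that the remaining minimally elliptic singularities are wild, and \emph{conjectured that every normal surface singularity which is not log canonical is wild}.

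For normal Gorenstein singularities, the conjecture was confirmed by Fern\'andez de Bobadilla and Romano-Vel\'azquez \cite{FR}, who constructed families of indecomposable modules of arbitrarily large dimension. A general normal singularity, however, has no Gorenstein covering which is \'etale in codimension one. For graded modules over reduced standard graded rings, the representation type is known from the works of Drozd and Greuel \cite{DG} and of Faenzi and Pons-Llopis \cite{FP}.

Less is known about non--isolated singularities. Buchweitz, Greuel and Schreyer \cite{BGS} showed that the hypersurfaces $A_\infty$ and $D_\infty$ have countable type. Burban and Drozd \cite{BDMemoir} found further rings of countable type and proved that degenerate cusps are tame. To our knowledge, it has remained open which other surface singularities are not wild.

In this paper, we answer this question for all two--dimensional Cohen--Macaulay germs, without assuming them to be normal, Gorenstein, graded or reduced. We show in Theorem \ref{T:main} that the following properties of such a singularity are equivalent.
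\begin{itemize}
\item It is not Cohen--Macaulay wild.
\item It has only nodes in codimension one, and the pair formed by its normalization and the conductor is log canonical.
\item It is a finite quotient of a smooth germ, a simple elliptic singularity, a cusp or a degenerate cusp.
\end{itemize}
The main point is the construction of wild families. The fact that singularities of the last kind are not wild is deduced from the classifications in \cite{Kahn,DGK,BDMemoir}.

Our starting point is the method by which Burban and Drozd \cite{BDGentle} study gentle algebras. They embed an algebra into a simpler one having the same radical, and replace each object by a \emph{triple}: an object over the larger algebra, an object over the semi--simple quotient, and a gluing map. This construction goes back to Milnor \cite{Milnor}, and was used for curves in \cite{DG} and for surfaces in \cite{BDMemoir}. We apply it to the punctured spectrum of a surface singularity. This is a one--dimensional scheme whose residue fields at closed points are fields of Laurent series, so that a gluing map can have zeros and poles of arbitrarily high order. Such a gluing map forces all morphisms to preserve a prescribed flag up to a small error. A related phenomenon is known for orbits on loop spaces of homogeneous varieties; see \cite{GN}.

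If the singularity is not nodal in codimension one, suitable gluing maps lead directly to wild matrix problems (Section \ref{S:nonnodal}). In the nodal case, the flags allow us to pass to coverings of the normalization which are ramified along the conductor. If the pair is not log canonical, one of these coverings has an exceptional curve of genus at least three. Extensions of trivial bundles along this curve give the wild family (Section \ref{S:nodal}). The relation between log canonicity and the size of the local fundamental group, which lies behind this step, is classical; see \cite{Wagreich,Neumann}.

\section{Generalities on surface singularities}\label{S:general}
Throughout, $\kk=\mathbb{C}$. A \emph{surface singularity} is the completed local ring $(A,\idm)$ of a complex analytic germ which is Cohen--Macaulay of dimension two. Nilpotent elements are allowed. We write $\CM(A)$ for the category of maximal Cohen--Macaulay $A$--modules and put $U:=\Spec(A)\setminus\{\idm\}$.

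The scheme $U$ is connected and one--dimensional. For a closed point $p\in U$, the local ring $(\kO_p,\idm_p)$ is Cohen--Macaulay and its residue field $K_p$ is isomorphic to $\kk((t))$. A coherent sheaf on $U$ is \emph{torsion free} if it has no non--zero sections supported at finitely many closed points. The functor $H^0(U,-)$ is an equivalence between torsion free sheaves and $\CM(A)$; see \cite[Section 3]{BDSurvey}. It need not preserve short exact sequences.

\begin{definition}
Let $\Lambda:=\kk[x_1,x_2,x_3]/(x_1,x_2,x_3)^2$. We call $A$ \emph{Cohen--Macaulay wild} if there is an exact $\kk$--linear functor $\Lambda-\mathsf{mod}\lar A-\mathsf{mod}$ with values in $\CM(A)$, which preserves indecomposability and sends non--isomorphic modules to non--isomorphic ones.
\end{definition}

Since $\Lambda$ is wild, such a functor then exists for the finite dimensional modules over any finitely generated $\kk$--algebra.

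\begin{lemma}\label{L:radical}
Let $p\in U$ be a singular closed point. Put $H_p:=(\idm_p:\idm_p)$, taken in the total ring of fractions of $\kO_p$, and $C_p:=H_p/\idm_p$. Then $\dim_{K_p}C_p\ge 2$. If $C_p$ is reduced, then $H_p$ is regular, it is the normalization of $\kO_p$, and its radical is $\idm_p$.
\end{lemma}

\begin{proof}
As $\kO_p$ has depth one, $(\kO_p:\idm_p)\ne\kO_p$. As $\idm_p$ is not invertible, $(\kO_p:\idm_p)=H_p$. This gives the first claim. If $C_p$ is reduced, then $\idm_p$ is the radical of the finite $\kO_p$--algebra $H_p$, and the ring of multipliers of this radical is $H_p$ itself. The first claim, applied to the localizations of $H_p$, shows that they are regular.
\end{proof}

\begin{definition}
The singularity $A$ is \emph{nodal in codimension one} if, for every singular closed point $p\in U$, the algebra $C_p$ is reduced and two--dimensional over $K_p$.

In this case $A$ is reduced. Its normalization is a product of normal local rings $A_i$. We write $X_i:=\Spec(A_i)$ and denote by $U_i$ its punctured spectrum. The \emph{conductor} $D_i\subset X_i$ is the reduced curve formed by the closures of the points lying over singular points of $U$. If $A$ is normal, then it is nodal in codimension one and the conductor is empty.
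\end{definition}

Take a resolution of $X_i$ on which the reduced exceptional divisor $E$ and the strict transform $\widetilde D$ of $D_i$ form a simple normal crossing divisor. There is a unique $\mathbb{Q}$--divisor $\Delta_0$ supported on $E$ such that $K+\widetilde D+\Delta_0$ has degree zero on each component of $E$. The pair $(X_i,D_i)$ is \emph{log canonical} if $\Delta_0\le E$. For surfaces, this numerical definition agrees with the usual one; see \cite[Section 4.1]{KM}.

Recall that a normal Gorenstein singularity is \emph{simple elliptic}, respectively a \emph{cusp}, if the exceptional divisor of its minimal resolution is a smooth elliptic curve, respectively a cycle of rational curves. \emph{Degenerate cusps} are the non--normal Gorenstein semi--log canonical singularities other than $A_\infty=\{xy=0\}$ and $D_\infty=\{x^2=y^2z\}$; see \cite[Theorem 4.21]{KSB}.

\begin{theorem}\label{T:main}
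For a surface singularity $A$, the following conditions are equivalent.
\begin{enumerate}
\item $A$ is not Cohen--Macaulay wild.
\item $A$ is nodal in codimension one and all pairs $(X_i,D_i)$ are log canonical.
\item $A\cong B^G$, where $B$ is regular, simple elliptic, a cusp or a degenerate cusp, and $G$ is a finite group of $\kk$--algebra automorphisms of $B$.
\end{enumerate}
If they hold, every indecomposable object of $\CM(A)$ is a direct summand of the restriction of an indecomposable object of $\CM(B)$. If they fail, already the modules which are locally free on $U$ form a wild category.
\end{theorem}

\begin{corollary}
A normal surface singularity is Cohen--Macaulay wild if and only if it is not log canonical. A non--normal Gorenstein surface singularity is Cohen--Macaulay wild if and only if it is neither $A_\infty$, nor $D_\infty$, nor a degenerate cusp.
\end{corollary}

\begin{example}
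For the hypersurface $x^2=y^3$ in three--space we have $C_p=K_p[\varepsilon]/(\varepsilon^2)$. For the hypersurface $xy(x+y)=0$, the algebra $C_p$ is again non--reduced. For the product of a line with the three coordinate axes, we have $C_p=K_p^3$. The surface $z\bigl(z-xy(x+y)\bigr)=0$ is nodal in codimension one, but the conductor on each of its two sheets consists of three concurrent lines. All these singularities are wild.
\end{example}

\begin{example}
The cone over the union of a line and a conic, which span $\mathbb{P}^3$ and meet in one point, satisfies condition (2). It is not $\mathbb{Q}$--Gorenstein. Thus condition (2) is weaker than being semi--log canonical.
\end{example}

\section{Category of triples and a criterion of wildness}\label{S:triples}
\subsection{Test families}
Let $P:=\kk[x_1,x_2,x_3]$ and $\Aff^3:=\Spec(P)$. In what follows, $V$ and $V'$ are finite dimensional $P$--modules. For a vector bundle $\kE$ on $U\times\Aff^3$, we denote by $\kE_V:=\kE\otimes_PV$ the induced vector bundle on $U$. The same subscript is used for other bundles and for matrices depending on $x_1,x_2,x_3$.

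\begin{definition}
We call $\kE$ a \emph{test family} if there are additive maps
$$
\rho:\Hom_U(\kE_V,\kE_{V'})\lar\Hom_P(V,V')
$$
which respect compositions and identities, and which send no non--zero idempotent to zero.
\end{definition}

\begin{proposition}\label{P:test}
If a test family exists, then $A$ is Cohen--Macaulay wild.
\end{proposition}

\begin{proof}
An isomorphism $\kE_V\cong\kE_{V'}$ gives an isomorphism $V\cong V'$. Let $V$ be indecomposable and let $e$ be an idempotent endomorphism of $\kE_V$. Then $\rho(e)=0$ or $\rho(1-e)=0$, so $e\in\{0,1\}$. Hence it suffices to find $s\in\Aff^3$ such that $V\mapsto H^0(U,\kE_V)$ is exact on modules supported at $s$; we then identify $\Lambda$ with $P/\idm_s^2$.

Choose a system of parameters $u,v$ of $A$ and a finitely generated $(A\otimes P)$--module $M$ extending $\kE$. The \v{C}ech complex $M_u\oplus M_v\to M_{uv}$ consists of flat $P$--modules, and its tensor product with $V$ computes the cohomology of $\kE_V$. Let $Z$ be its kernel and $Q$ its cokernel.

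The module $Q$ is the increasing union of the images $Q_n$ of $(uv)^{-n}M$. Each $Q_n$ is a quotient of $M/(u^n,v^n)M$, so it is finitely generated over $P$ and locally free on a dense open subset of $\Aff^3$. Since $\kk$ is uncountable, these open subsets have a common closed point $s$. Then $Q$ is flat at $s$. It follows that $Z$ is flat at $s$, and that $H^0(U,\kE_V)=Z\otimes_PV$ for every $V$ supported at $s$.
\end{proof}

We shall use the following remark several times: since $U$ is connected, an idempotent endomorphism of a vector bundle on $U$ is zero as soon as it vanishes on one fibre.

\subsection{Triples}\label{SS:triples}
Let $S$ be a finite set of singular closed points of $U$. For each $p\in S$, choose a $K_p$--subalgebra $C'_p\subseteq C_p$. Replacing $\kO_p$ by the preimage of $C'_p$ in $H_p$, we obtain a finite morphism $\nu:U'\to U$ which is an isomorphism outside $S$. The ring $\kO_p$ is the pull--back of the diagram
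$$
(\nu_*\kO_{U'})_p\lar C'_p\longleftarrow K_p.
$$
Consider a triple $\bigl(\kN,(K_p^r\otimes P)_{p\in S},(\theta_p)_{p\in S}\bigr)$, where
\begin{itemize}
\item $\kN$ is a vector bundle of rank $r$ on $U'\times\Aff^3$, whose restriction to $\Spec(C'_p)\times\Aff^3$ is trivialized for each $p\in S$;
\item $\theta_p\in\GL_r(C'_p\otimes P)$ is a \emph{gluing map}.
\end{itemize}
Let $\kE\subseteq\nu_*\kN$ consist of the sections whose value at each $p\in S$ lies in $\theta_p(K_p^r\otimes P)$. By Milnor's patching theorem \cite[\S2]{Milnor}, $\kE$ is a vector bundle on $U\times\Aff^3$, its pull--back to $U'\times\Aff^3$ is $\kN$, and its fibre at $p$ is $K_p^r\otimes P$.

Consequently, a morphism $\kE_V\to\kE_{V'}$ functorially induces a morphism $f:\kN_V\to\kN_{V'}$ and $K_p$--linear maps $\varphi_p:K_p^r\otimes V\to K_p^r\otimes V'$, such that
\begin{equation}\label{E:triple}
f(p)\,\theta_{p,V}=\theta_{p,V'}\,\varphi_p.
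\end{equation}
We view $f(p)$ and $\varphi_p$ as $r\times r$ matrices with entries in $C'_p\otimes\Hom_\kk(V,V')$ and $K_p\otimes\Hom_\kk(V,V')$, respectively. Statements about integrality or orders of vanishing refer to the first tensor factor.

The ring $H^0(U',\kO_{U'})$ is finite over $A$. Its image in $C'_p$ therefore lies in a subalgebra which is finite over $\kk[[t]]\subset K_p$. If $\kN$ is trivial, then all entries of $f(p)$ belong to this subalgebra, whatever $V$, $V'$ and $f$ are.

\section{Singularities which are not nodal in codimension one}\label{S:nonnodal}
In this section, $S=\{p\}$, $K:=K_p=\kk((t))$, and $\kN$ is trivial. We drop the index $p$ from $\theta_p$ and $\varphi_p$.

\begin{proposition}\label{P:nilpotent}
If $C_p$ is not reduced, then a test family exists.
\end{proposition}

\begin{proof}
Choose $0\ne\varepsilon\in C_p$ with $\varepsilon^2=0$ and put $C'_p:=K\oplus K\varepsilon$. There is a constant $c$ such that we always have $f(p)=f_0+\varepsilon f_1$ with $f_0$ and $t^cf_1$ integral. Take $r=6$ and
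$$
T:=\begin{pmatrix}
1&0&0&0&0&0\\
0&1&0&0&0&0\\
1&1&t&0&0&0\\
1&x_1&0&t&0&0\\
1&x_2&0&0&t&0\\
1&x_3&0&0&0&t
\end{pmatrix},\qquad
\begin{aligned}
\Delta&:=\diag(1,2,\dots,6),\\
\xi&:=t^{-c-2}\,T^{-1}\Delta T,\\
\theta&:=1+\varepsilon\xi.
\end{aligned}
$$
Equation (\ref{E:triple}) says that $\varphi=f_0$ and $\xi_{V'}\varphi-\varphi\xi_V=f_1$. Put $\psi:=T_{V'}\varphi T_V^{-1}$. Since $T$ and $tT^{-1}$ are integral,
$$
\Delta\psi-\psi\Delta=t^{c+2}\,T_{V'}f_1T_V^{-1}\equiv0\pmod t.
$$
Hence the off--diagonal entries of $\psi$ are divisible by $t$. The matrix $\psi T_V=T_{V'}\varphi$ is integral, and each row of $T$ contains an entry $1$. Therefore the diagonal entries of $\psi$ are integral as well. Let $\psi_1,\dots,\psi_6\in\Hom_\kk(V,V')$ be their residues modulo $t$.

Reduce the first two columns of $\psi T_V=T_{V'}\varphi$ modulo $t$. The first two rows show that the upper left $2\times2$ block of $\varphi$ is congruent to $\diag(\psi_1,\psi_2)$. The third row gives $\psi_1=\psi_3=\psi_2$. The last three rows give $\psi_{3+j}=\psi_1$ and $\psi_1x_j=x_j\psi_1$ for $j=1,2,3$. Thus $\psi\equiv1\otimes\psi_1\pmod t$ with $\psi_1\in\Hom_P(V,V')$.

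We assign $\psi_1$ to the given morphism. This respects sums, compositions and identities. If an idempotent is sent to zero, then $\psi$ is an idempotent divisible by $t$. Hence $\varphi=0$, and the idempotent is zero.
\end{proof}

\begin{proposition}\label{P:threebranches}
If $C:=C_p$ is reduced and $d:=\dim_KC\ge3$, then a test family exists.
\end{proposition}

\begin{proof}
Take $C'_p=C$ and $r=4$.

\smallskip\noindent
\underline{Step 1}. Let $\mathfrak n\subset\Mat_4(C)$ be the space of strictly lower triangular matrices, and let $\pi:\Mat_4(C)\to\mathfrak n$ be the projection killing the upper triangular ones. We claim that for some $g\in\GL_4(C)$ the map
$$
\mu:\Mat_4(K)\lar\mathfrak n,\qquad a\mapsto\pi(gag^{-1})
$$
has kernel $K\cdot1$. This is a Zariski open condition on the $K$--vector space $\Mat_4(C)$, so it is enough to satisfy it over $\overline K$. There $C$ becomes $\overline K^{\,d}$, and the kernel of $\mu$ is the common stabilizer of $d$ complete flags. Two opposite flags are stabilized only by diagonal matrices. A third flag starting with the vector $(1,1,1,1)$ leaves only scalars. The claim follows.

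The cokernel of $\mu$ has dimension $6d-15\ge3$. Choose integral matrices $\eta_1,\eta_2,\eta_3\in\mathfrak n$ which are linearly independent modulo the image of $\mu$.

\smallskip\noindent
\underline{Step 2}. Extend the $t$--adic absolute value to the fields of which $C$ is the product. We use maximum norms on $C$, on matrices, and on their tensor products with $\Hom_\kk(V,V')$, the field $\kk$ being trivially valued. Let $Z\subset\Mat_4(K)$ be the subspace of matrices with zero $(1,1)$--entry. The map
$$
K^3\oplus Z\lar\mathfrak n,\qquad(\kappa,\varphi_1)\mapsto\textstyle\sum_j\eta_j\kappa_j+\mu(\varphi_1)
$$
is injective. Hence there is $c\ge1$ such that, for $m:=\max\bigl(\|\kappa\|,\|\varphi_1\|\bigr)$,
\begin{equation}\label{E:norms}
\Bigl\|\sum_j\eta_j\kappa_j+\mu(\varphi_1)\Bigr\|\ge c^{-1}m
\quad\text{and}\quad
\|g\varphi_1g^{-1}\|\le c\|\varphi_1\|.
\end{equation}
These inequalities remain true, with the same $c$, after tensoring with $\Hom_\kk(V,V')$. Fix an integer $a\ge1$ with $c^2|t|^a<1$, and put
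$$
u:=1+t^a\sum_j\eta_jx_j,\qquad
\delta:=\diag\bigl(t^{-2a},t^{-4a},t^{-6a},t^{-8a}\bigr),\qquad
\theta:=\delta ug.
$$

\smallskip\noindent
\underline{Step 3}. Given a morphism $\kE_V\to\kE_{V'}$, equation (\ref{E:triple}) yields
$$
b:=u_{V'}\,g\varphi g^{-1}u_V^{-1}=\delta^{-1}f(p)\delta,
\qquad\text{that is,}\qquad b_{ij}=t^{2a(i-j)}f(p)_{ij}.
$$
As $f(p)$ is integral, $\|\pi(b)\|\le|t|^{2a}$ and $\|b_{11}\|\le1$.

Write $\varphi=1\otimes\varphi_0+\varphi_1$ with $\varphi_0\in K\otimes\Hom_\kk(V,V')$ and $\varphi_1\in Z\otimes\Hom_\kk(V,V')$. Put $\kappa_j:=t^a(x_j\varphi_0-\varphi_0x_j)$, and define $m$ as in Step 2. Then
\begin{align*}
b&=1\otimes\varphi_0+\Bigl(\sum_j\eta_j\kappa_j\Bigr)u_V^{-1}+u_{V'}\,g\varphi_1g^{-1}u_V^{-1}\\
&=1\otimes\varphi_0+\sum_j\eta_j\kappa_j+g\varphi_1g^{-1}+b',
\qquad\text{where }\|b'\|\le c|t|^am.
\end{align*}
Since $c|t|^a<c^{-1}$, applying $\pi$ and (\ref{E:norms}) gives $c^{-1}m\le\|\pi(b)\|\le|t|^{2a}$. Thus $cm<|t|^a$. It follows that $\varphi_1$ and all $x_j\varphi_0-\varphi_0x_j$ are divisible by $t$. Moreover, $\|b_{11}-\varphi_0\|<1$, so $\varphi_0$ is integral.

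Hence $\varphi\equiv1\otimes\rho\pmod t$ for a unique $\rho\in\Hom_P(V,V')$. We conclude as in the proof of Proposition \ref{P:nilpotent}.
\end{proof}

\noindent
\textbf{Summary}. By Lemma \ref{L:radical} and the last two propositions, every surface singularity which is not nodal in codimension one has a test family. This includes all non--reduced ones.

\section{Coverings of the normalization and flags along the conductor}\label{S:nodal}
In this section, $A$ is nodal in codimension one, and one of the pairs, say $(X_0,D_0)$, is not log canonical. The conductor $D_0$ may be empty.

\subsection{A covering with an exceptional curve of large genus}
\begin{proposition}\label{P:cover}
There exist a finite Galois covering $X^\sharp\to X_0$ with group $G$ and a $G$--equivariant resolution $Y\to X^\sharp$ with the following properties.
\begin{itemize}
\item $X^\sharp$ is normal and local, and the covering is \'etale outside $D_0$ and the closed point.
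\item The reduced exceptional divisor $E\subset Y$ and the strict transform $D^\sharp$ of the reduced preimage of $D_0$ form a simple normal crossing divisor.
\item Some component of $E$ has genus at least three.
\end{itemize}
\end{proposition}

\begin{proof}
The pair $(X_0,D_0)$ is the completion of an analytic pair. We work with the latter and complete at the end. Take a resolution $Y_0$ whose exceptional divisor $F$ and the strict transform $\widetilde D$ of $D_0$ form a simple normal crossing divisor. We assume that no $(-1)$--curve can be contracted while keeping this property.

\smallskip\noindent
\underline{Step 1}. The \emph{valency} of a component of $F$ is the number of its intersection points with the rest of $F+\widetilde D$. Call a component \emph{branching} if it has positive genus or valency at least three. A \emph{twig} is a chain $F_1,\dots,F_l$ of non--branching components such that $F_1$ meets a branching component and $F_l$ has valency one. By minimality, $F_j^2\le-2$ for all $j$. Hence the determinant $r$ of the negated intersection matrix of a twig is at least two.

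Let $F_v$ be a branching component of genus $g_v$, and let $b_v$ be the number of its intersection points which do not lie on twigs. Put
$$
\chi_v:=2-2g_v-b_v-\sum_{\text{twigs at }F_v}\Bigl(1-\frac1r\Bigr).
$$
We claim that $\chi_v<0$ for some $v$.

On each twig, there is a unique $\mathbb{Q}$--divisor $\beta=\sum\beta_jF_j$ with $\beta\cdot F_l=-1$ and $\beta\cdot F_j=0$ for $j<l$. It is effective, and $\beta_1=1/r$ by Cramer's rule. Let $\Delta$ be $F$ minus the sum of these divisors. By adjunction, $K+\widetilde D+\Delta$ has degree $0$ on the curves of the twigs, degree $-\chi_v$ on $F_v$, and degree at most $0$ on the other components.

If all $\chi_v\ge0$, then $\Delta-\Delta_0$ has non--positive degree on every component of $F$. As the intersection form is negative definite, $\Delta-\Delta_0$ is effective. Then $\Delta_0\le\Delta\le F$, so the pair is log canonical. This contradiction proves the claim. Fix $v$ with $\chi_v<0$.

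\smallskip\noindent
\underline{Step 2}. Let $M$ be the link of $X_0$ with a tubular neighbourhood of the link of $D_0$ removed. This manifold is obtained by plumbing along $F+\widetilde D$; see \cite{Neumann}. It is glued along tori from thickened tori and from Seifert manifolds $M_w$, one for each branching component $F_w$. The base orbifold of $M_w$ has genus $g_w$, has $b_w$ boundary circles, and has one cone point of order $r$ for each twig at $F_w$. Since $F_w$ is branching, this orbifold is not a disc with at most one cone point. Therefore the boundary tori of all pieces are incompressible, and $\pi_1(M_v)$ embeds into $\pi_1(M)$.

Let $h\in\pi_1(M_v)$ be the class of a regular fibre; it is central. The quotient $\Phi:=\pi_1(M_v)/\langle h\rangle$ is the fundamental group of an orientable orbifold of Euler characteristic $\chi_v<0$. So $\Phi$ is infinite and has trivial centre. A small loop around an intersection point on $F_v$ has order $r$ in $\Phi$ if the point lies on a twig of determinant $r$. Otherwise it has infinite order.

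Let $\Sigma\subset\Phi\setminus\{1\}$ be finite. For each $w\in\Sigma$, choose $w'\in\Phi$ not commuting with $w$, and lift both elements to $\pi_1(M_v)$. By Hempel's theorem \cite{Hempel}, the fundamental group of a compact Haken or Seifert manifold is residually finite. Hence there is a surjection $\phi:\pi_1(M)\to G$ onto a finite group under which none of these pairs commute. As $h$ is central, every $w\in\Sigma$ has non--trivial image in
$$
H:=\phi\bigl(\pi_1(M_v)\bigr)/\langle\phi(h)\rangle.
$$
Fix an integer $n>2b_v/|\chi_v|$. Choosing $\Sigma$ large enough, we can ensure that $|H|\ge8/|\chi_v|$, that the loops at the twigs keep their orders in $H$, and that the other $b_v$ loops have order at least $n$ in $H$.

\smallskip\noindent
\underline{Step 3}. By the theorem of Grauert and Remmert, $\phi$ defines a normal Galois covering $X^\sharp\to X_0$ with group $G$. Consider the normalization of $Y_0$ in this covering. A suitable curve over $F_v$ has decomposition group $\phi(\pi_1(M_v))$ and inertia group $\langle\phi(h)\rangle$. Its normalization is thus a Galois covering of $F_v$ with group $H$. By the Riemann--Hurwitz formula, its genus $g$ satisfies
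$$
2g-2\ge|H|\Bigl(|\chi_v|-\frac{b_v}{n}\Bigr)\ge\frac{|H|\,|\chi_v|}{2}\ge4.
$$
An equivariant log resolution $Y$ of this normalization has the required properties.
\end{proof}

\subsection{Equivariant bundles on the resolution}
We keep the notation of Proposition \ref{P:cover}, with $Y$ regarded as a scheme over the complete local scheme $X^\sharp$. A vector bundle on $Y$ is \emph{unipotent} if it is an iterated extension of copies of $\kO_Y$. We write $\kO(*E):=\bigcup_n\kO_Y(nE)$. The following vanishing is standard.

\begin{lemma}\label{L:vanishing}
Let $\kH$ be unipotent, and let $\kL$ be a line bundle of non--positive degree on every component of $E$. Then $H^0\bigl(Y,\kH\otimes\kL\otimes(\kO(*E)/\kO_Y)\bigr)=0$.
\end{lemma}

\begin{proof}
By induction on the rank, we may assume that $\kH=\kO_Y$. The sheaf $\kO(*E)/\kO_Y$ has no non--zero sections with finite support. A non--zero global section therefore has a polar divisor $Z>0$ supported on $E$. Its leading term is a non--zero section of $\kL(Z)$ on each component of $Z$. Hence $\kL\cdot Z+Z^2\ge0$, which is impossible because $\kL\cdot Z\le0$ and $Z^2<0$.
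\end{proof}

\begin{lemma}\label{L:quiver}
There are finite dimensional $G$--modules $L_1,L_2$ and a $G$--equivariant extension
\begin{equation}\label{E:extension}
0\lar\kO\otimes L_2\lar\kF\lar\kO\otimes L_1\lar0
\end{equation}
on $Y\times\Aff^3$, together with additive maps
$$
\bar\rho:\Hom_G\bigl(\kF_V|_E,\kF_{V'}|_E\bigr)\lar\Hom_P(V,V')
$$
which respect compositions and identities, and send no non--zero idempotent to zero.
\end{lemma}

\begin{proof}
The $G$--module $W:=H^1(E,\kO_E)$ has dimension at least three. Consider the category of triples $(N_1,N_2,\xi)$, where $N_1,N_2$ are finite dimensional $G$--modules and $\xi\in\Hom_G(N_1,W\otimes N_2)$. It is the category of representations of a bipartite quiver, whose vertex set consists of two copies of the set of simple $G$--modules. On the dimension vector of $(\kk G,\kk G)$, the Tits form takes the value $2|G|-|G|\dim W<0$. So the quiver has a connected component which is neither Dynkin nor Euclidean.

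Such a quiver is strictly wild; see \cite[Chapters XVIII and XIX]{SS}. In particular, it has a representation by free $P$--modules of finite rank whose tensor product with $V$ is a fully faithful functor of $V$. We write this representation as $(L_1\otimes P,L_2\otimes P,\xi)$.

Each map $\xi_V$ is injective. Otherwise its kernel gives a simple direct summand of the representation attached to $V$. By full faithfulness, this summand comes from a direct summand of $V$. Then $L_1\oplus L_2$ is simple and $\xi=0$, which contradicts full faithfulness.

The map $H^1(Y,\kO_Y)\to W$ is surjective, and so it has a $G$--equivariant section. Applying this section to $\xi$, we get the class of an extension (\ref{E:extension}). Since $H^0(E,\kO_E)=\kk$ and $\xi_V$ is injective, $H^0(E,\kF_V|_E)=L_2\otimes V$. Hence an equivariant morphism $\kF_V|_E\to\kF_{V'}|_E$ respects the restrictions of (\ref{E:extension}). The induced maps on the outer terms form a morphism of quiver representations, and this comes from a unique $P$--linear map $V\to V'$. This defines $\bar\rho$. An endomorphism killed by $\bar\rho$ has square zero.
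\end{proof}

\subsection{Descent and gluing}
\begin{theorem}\label{T:nodal}
If $A$ is nodal in codimension one and $(X_0,D_0)$ is not log canonical, then a test family exists.
\end{theorem}

\begin{proof}
We apply Subsection \ref{SS:triples} to the normalization $U'=\bigsqcup U_i$ of $U$. Thus $S$ is the set of all singular points and $C'_p=C_p$. Let $r$ be the rank of $\kF$, and let $\varpi:Y\setminus E\to U_0$ be the covering. Define $\kN$ to be $(\varpi_*\kF)^G$ over $U_0$, and the trivial bundle of rank $r$ over the other $U_i$.

Let $f:\kN_V\to\kN_{V'}$ be any morphism. By Galois descent, it defines a $G$--invariant section $f^\sharp$ of the unipotent bundle $\kH:=\kF_V^\vee\otimes\kF_{V'}$ over $Y\setminus(E\cup D^\sharp)$. All constants below are independent of $V$, $V'$ and $f$.

\smallskip\noindent
\underline{Step 1: local bases}. Let $q\in U_0$ be the generic point of a branch of $D_0$. Choose a branch of $D^\sharp$ over it, and let $y$ be the point where this branch meets $E$. The stabilizer $G_y$ is the decomposition group of the branch. Choose eigenvectors $s,\tau$ of $G_y$ such that $\widehat\kO_{Y,y}=\kk[[s,\tau]]$, $D^\sharp=\{s=0\}$ and $E=\{\tau=0\}$. The inertia group is the stabilizer of $\tau$ in $G_y$. It is cyclic, of order $e_q$ say, and acts faithfully on $s$. We have
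$$
\widehat\kO_{U_0,q}=\bigl(\kk((\tau))[[s]]\bigr)^{G_y}\subseteq\kk((\tau))[[s^{e_q}]].
$$
The residue at $q$ of an element of this ring is its constant term in $s$.

Over $\widehat\kO_{Y,y}\otimes P$, the sequence (\ref{E:extension}) splits $G_y$--equivariantly. So $\kF$ has there a basis $\epsilon_1,\dots,\epsilon_r$ of eigenvectors. Choose integers $0\le a_i<e_q$ and $b_i$ such that $n_i:=s^{a_i}\tau^{b_i}\epsilon_i$ is invariant, and order the basis so that $a_1\ge\dots\ge a_r$. The $n_i$ form a basis of $\kN$ over $\widehat\kO_{U_0,q}\otimes P$. We use it to trivialize the fibre of $\kN$ at $q$.

If $(f_{ij})$ is the matrix of $f$ in the basis $(n_i)$, then the matrix of $f^\sharp$ in the basis $(\epsilon_i)$ is
\begin{equation}\label{E:entries}
f^\sharp_{ij}=s^{a_i-a_j}\,\tau^{b_i-b_j}f_{ij}.
\end{equation}
Note that $|a_i-a_j|<e_q$ and that $f_{ij}$ is a series in $s^{e_q}$. Hence $f^\sharp_{ij}$ can have a pole along $s=0$ only if $a_i<a_j$, which forces $i>j$. In that case its polar part is
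\begin{equation}\label{E:polar}
s^{a_i-a_j}\,\tau^{b_i-b_j}f_{ij}(q).
\end{equation}
In particular, for $e:=|G|$, the section $f^\sharp$ extends to a section of $\kH(eD^\sharp)$ over $Y\setminus E$.

\smallskip\noindent
\underline{Step 2: a uniform bound}. Fix a divisor $Z$ supported on $E$ such that $eD^\sharp+Z$ has non--positive degree on all components of $E$. By Lemma \ref{L:vanishing}, $f^\sharp\in H^0\bigl(Y,\kH(eD^\sharp+Z)\bigr)$. Taking the coefficient of $s^{a_i-a_j}$ in (\ref{E:entries}), we see that the pole orders of all $f_{ij}(q)$ are bounded by a constant. Over the other components $U_i$, the morphism $f$ is a matrix over $A_i$, so its values are integral.

Choose a uniformizer $t_p$ of $K_p$ for each $p\in S$. We have shown that there is a constant $c$ such that $t_p^cf(p)$ is integral for all $p\in S$.

\smallskip\noindent
\underline{Step 3: gluing maps}. Let $p\in S$, and let $\sigma$ be the non--trivial automorphism of the quadratic \'etale algebra $C_p$ over $K_p$. Write $i':=r+1-i$. For a positive integer $N$, let $J$ be the antidiagonal matrix with entries
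$$
J_{ii'}=t_p^{N(i-i')}.
$$
Then $J\sigma(J)=J^2=1$. By Hilbert's Theorem 90, there is $\theta_p\in\GL_r(C_p)$ with $J=\theta_p\,\sigma(\theta_p)^{-1}$. Let $\kE$ be the bundle defined by $\kN$ and these gluing maps.

Suppose now that $f$ comes from a morphism $\kE_V\to\kE_{V'}$. By (\ref{E:triple}), the matrix $\theta_p^{-1}f(p)\theta_p$ is $\sigma$--invariant. Therefore $f(p)=J\sigma(f(p))J^{-1}$, that is,
$$
f(p)_{ij}=t_p^{2N(i-j)}\,\sigma\bigl(f(p)_{i'j'}\bigr).
$$
By Step 2, the entries with $i>j$ are divisible by $t_p^{2N-c}$. The constant $c$ does not depend on $N$. We may thus fix $N$ so large that all polar parts (\ref{E:polar}) belong to $s^{-e}\tau\,\kk[[s,\tau]]$.

\smallskip\noindent
\underline{Step 4: restriction to $E$}. Consider the following sheaves of rational functions on $Y$:
$$
\kS:=\kO_Y+\kO_Y(eD^\sharp-E)\;\subseteq\;\kS':=\kO(*E)+\kO_Y(eD^\sharp-E).
$$
Since $\kO(*E)\cap\kO_Y(eD^\sharp-E)=\kO_Y(-E)$, we have
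$$
\kS'/\kS\cong\kO(*E)/\kO_Y\qquad\text{and}\qquad\kS/\kO_Y(eD^\sharp-E)\cong\kO_E.
$$
We claim that $f^\sharp\in H^0(Y,\kH\otimes\kS')$. Outside $E\cap D^\sharp$, this follows from Step 1. At the chosen points $y$, it follows from Step 3. At the remaining points of $E\cap D^\sharp$, it follows from $G$--invariance.

Lemma \ref{L:vanishing} now gives $f^\sharp\in H^0(Y,\kH\otimes\kS)$. Its image $f_E\in H^0(E,\kH|_E)$ is an equivariant morphism $\kF_V|_E\to\kF_{V'}|_E$. At the generic points of $E$, the section $f^\sharp$ is regular and $f_E$ is its ordinary restriction. As $E$ is reduced, the assignment $f\mapsto f_E$ respects sums, compositions and identities.

We send the given morphism $\kE_V\to\kE_{V'}$ to $\bar\rho(f_E)$. If an idempotent is sent to zero, then $f_E=0$ by Lemma \ref{L:quiver}. At a generic point of $E$, the map $f^\sharp$ is then an idempotent matrix over a local ring with zero reduction. So $f^\sharp=0$. The idempotent thus vanishes at a generic point of $U$, and hence everywhere.
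\end{proof}

\section{The log canonical case and quotients of degenerate cusps}\label{S:tame}
\begin{proposition}\label{P:quotient}
Condition \textup{(2)} of Theorem \ref{T:main} implies condition \textup{(3)}. If $A$ is not normal, one can take for $B$ a degenerate cusp and for $G$ a group of order at most two.
\end{proposition}

\begin{proof}
A normal log canonical surface singularity is either a quotient singularity, or a cyclic quotient of a simple elliptic singularity or of a cusp; see \cite[Section 9]{Kawamata}.

Suppose that $A$ is not normal. As $U$ is connected, every $D_i$ is non--empty. By the classification of log canonical pairs with non--zero reduced boundary (\cite[Theorem 4.15]{KM} and \cite[Section 3.3]{Kollar}), each $(X_i,D_i)$ has one of the following forms.
\begin{itemize}
\item[(I)] The quotient of $(\Aff^2,\{x=0\})$ by a diagonal cyclic group acting freely outside the origin.
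\item[(II)] The quotient of $(\Aff^2,\{xy=0\})$ by such a group.
\item[(III)] The quotient of a pair of type (II) by an involution which is free outside the closed point and interchanges the two branches.
\end{itemize}
The automorphisms of the algebras $C_p$ define an involution $\sigma$ of the disjoint union of all branches of the $D_i$. It either identifies a branch with another one, or acts non--trivially on a single branch. Since $A=H^0(U,\kO_U)$, the ring $A$ consists of the functions on $\bigsqcup X_i$ whose restriction to the branches is $\sigma$--invariant.

Each $X_i$ carries at most two branches. So the components form either a cycle of pairs of type (II), or a chain. Each end of the chain is a component of type (I), a component of type (III), or a branch preserved by $\sigma$.

\smallskip\noindent
\underline{Step 1}. We show that a ring $B$ glued in this way from a cycle of pairs of type (II) is a degenerate cusp. It is local, it is Cohen--Macaulay because it is the ring of functions on its punctured spectrum, and it satisfies condition (2). It is neither $A_\infty$ nor $D_\infty$, since for these each component of the normalization carries only one branch. It remains to check that $B$ is Gorenstein.

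Orient the cycle. On the $i$--th component, a suitable multiple $\eta_i$ of $dx\wedge dy/xy$ generates $\omega_{X_i}(D_i)$ and has residue $-dt/t$ on the first branch and $dt/t$ on the second. Here $t$ is a coordinate on the respective branch. A change of coordinate multiplies $dt/t$ by a unit with constant term $1$. The curve $D_i$ is a node, so any two functions on its branches with equal constant terms come from a function on $X_i$. We may therefore multiply $\eta_i$ by a unit, equal to $1$ on the first branch, so that its residue on the second branch becomes opposite to that of $\eta_{i+1}$.

The forms $\eta_i$ then define a nowhere vanishing section of the dualizing sheaf on the punctured spectrum of $B$. The canonical module has depth two, so it is free.

\smallskip\noindent
\underline{Step 2}. In the case of a chain, we double it as follows.
\begin{itemize}
\item A component of type (II) is replaced by two copies of itself.
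\item A component of type (III) is replaced by its double covering of type (II).
\item To a component of type (I) we add the image of $\{y=0\}$, which turns it into a pair of type (II). We take two copies and identify their added branches.
\end{itemize}
The result has an involution $\iota$. Over each original branch $b$ lie two copies $b^+$ and $b^-$, interchanged by $\iota$. If $\sigma(b)\ne b$, we glue $b^\pm$ to $\sigma(b)^\pm$ by $\sigma$. If $\sigma(b)=b$, we glue $b^+$ to $b^-$ by $\sigma$.

This gives a cycle of pairs of type (II), on whose ring $B$ the involution $\iota$ acts. An $\iota$--invariant function is a function on $\bigsqcup X_i$. The gluing conditions along the added branches hold for it automatically, and the other gluing conditions are exactly those defining $A$. Hence $A=B^\iota$.
\end{proof}

We now use the known classifications.

\begin{theorem}[\cite{Kahn,DGK,BDMemoir}]\label{T:known}
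Let $B$ be simple elliptic, a cusp or a degenerate cusp. The indecomposable objects of $\CM(B)$ are classified by countably many discrete data together with at most one continuous parameter. This parameter is a point of an elliptic curve in the first case and an element of $\kk^*$ in the other two.
\end{theorem}

In the first two cases, a module is determined by the restriction of its reflexive pull--back to the exceptional curve. In the third case, it is determined by the canonical form of its triple. These constructions commute with automorphisms of the field $\kk$. So an automorphism which fixes a field of definition of $B$, of its exceptional curve or its conductor square, and of the continuous parameter, also fixes the isomorphism class of the module.

\begin{proposition}\label{P:notwild}
Let $A=B^G$ be as in condition \textup{(3)} of Theorem \ref{T:main}. Then each indecomposable object of $\CM(A)$ is a direct summand of the restriction of an indecomposable object of $\CM(B)$. Moreover, $A$ is not Cohen--Macaulay wild.
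\end{proposition}

\begin{proof}
Averaging over $G$ shows that $A$ is a direct summand of the $A$--module $B$. Let $M\in\CM(A)$. Restrict $B\otimes_AM$ to $U$, divide by its torsion, and take global sections. The result is a maximal Cohen--Macaulay $B$--module which has $M$ as a direct summand over $A$. The first claim now follows from the Krull--Remak--Schmidt theorem.

Suppose that $A$ is wild. An exact $\kk$--linear functor on $\Lambda-\mathsf{mod}$ has the form $T\otimes_\Lambda-$, where $T$ is a bimodule, finitely generated over $A$. The rings $A\subseteq B$, the bimodule $T$ and the data mentioned after Theorem \ref{T:known} are described by countably many coefficients of power series. Let $\kk_0\subset\kk$ be a countable algebraically closed field containing them. Then $\Aut(\kk/\kk_0)$ acts on the isomorphism classes of modules over $A$ and over $B$, compatibly with restriction.

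The modules
$$
M_{a,b}:=T\otimes_\Lambda\Lambda/(x_2-ax_1,\,x_3-bx_1),\qquad a,b\in\kk,
$$
are indecomposable and pairwise non--isomorphic. An automorphism $\gamma\in\Aut(\kk/\kk_0)$ sends the class of $M_{a,b}$ to that of $M_{\gamma(a),\gamma(b)}$.

Take $a,b$ algebraically independent over $\kk_0$, and choose an indecomposable $N\in\CM(B)$ which has $M_{a,b}$ as a direct summand. By Theorem \ref{T:known}, the class of $N$ is fixed by $\Aut(\kk/\kk_1)$ for some extension $\kk_1$ of $\kk_0$ of transcendence degree at most one. If $B$ is regular, this is clear because $N\cong B$. As $N$ has only finitely many indecomposable summands over $A$, the orbit of $(a,b)$ under $\Aut(\kk/\kk_1)$ is finite. But $a$ or $b$ is transcendental over $\kk_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If condition (2) fails, a test family exists by Proposition \ref{P:nilpotent}, Proposition \ref{P:threebranches} or Theorem \ref{T:nodal}. By Proposition \ref{P:test}, $A$ is wild, and the modules constructed there are locally free on $U$. Thus (1) implies (2). Proposition \ref{P:quotient} shows that (2) implies (3). Proposition \ref{P:notwild} shows that (3) implies (1), and gives the statement on direct summands.
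\end{proof}

\begin{remark}
In the non--wild cases, Theorems \ref{T:main} and \ref{T:known} show that the indecomposable modules depend on at most one continuous parameter. We have not worked out an irredundant list of them for the rings $B^\iota$ of Proposition \ref{P:quotient}. The case of positive characteristic is not covered, since our arguments use the topological fundamental group and averaging over finite groups.
\end{remark}

\end{document}
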